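\documentclass[reqno,12pt]{amsart}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}

\newtheorem{theo}{Theorem}
\newtheorem{coro}{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}

\theoremstyle{remark}
\newtheorem*{Remark}{Remark}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\T{\mathbb{T}}
\def\al{\alpha}
\def\ep{\varepsilon}
\def\si{\sigma}
\def\dd{\textup{d}}
\def\cS{\mathcal{S}}
\def\cP{\mathcal{P}}
\def\cQ{\mathcal{Q}}
\def\cR{\mathcal{R}}
\def\cF{\mathcal{F}}
\def\cH{\mathcal{H}}
\def\cN{\mathcal{N}}
\def\cO{\mathcal{O}}

\title[]{Fourier series over the primes\\ and the large sieve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the series $\sum_p e^{2i\pi px}/p^s$, where $p$ runs through the primes. We prove that it diverges almost everywhere when $s<1/2$, and that its set of divergence has Hausdorff dimension $2(1-s)$ when $1/2\le s<1$. For $s>1$ its sum is multifractal: for every $h\in[s-1,s-1/2]$, the points with H\"older exponent $h$ form a set of dimension $2(h-s+1)$.

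These results are unconditional and use no $L$-function. They hold with the same dimensions for every set of primes of positive upper relative density, for Chen primes, and for sifted sets of any positive sieve dimension that are as large as the sieve allows.

The main step is a local version of the large sieve argument. It shows that one value of maximal size of the exponential sum forces large values near a positive proportion of the points of every interval.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Riemann's function
$$
\sum_{n=1}^\infty \frac{\sin(\pi n^2x)}{n^2}
$$
is the model of a Fourier series whose local behavior is governed by arithmetic. Jaffard~\cite{Jaf1} proved that its points of H\"older exponent $h\in[\frac12,\frac34]$ form a set of dimension $4h-2$. With $n^s$, $s\le1$, in the denominator, the first question is that of convergence. Rivoal and Seuret~\cite{RS} gave Diophantine conditions for it, and Seuret and Ubis~\cite{SU} located the threshold between convergence and divergence. All these works rest on the precise evaluation of quadratic exponential sums. When no such evaluation exists, much less is known. For polynomial frequencies of higher degree, for instance, Chamizo and Ubis~\cite{CU} obtained upper and lower bounds for the spectrum of singularities.

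We consider the same two questions for the other exponential sum of Hardy and Littlewood, the sum over primes~\cite{HL}, that is, for the series
\begin{equation}\label{eq:primes}
\sum_{p}\frac{e(px)}{p^s},\qquad e(x)=e^{2i\pi x}.
\end{equation}
The circle method predicts that for a reduced fraction $a/q$,
\begin{equation}\label{eq:major}
\sum_{p\le N}e(pa/q)\approx\frac{\mu(q)}{\varphi(q)}\,\frac N{\log N}.
\end{equation}
To treat~\eqref{eq:primes} as one treats Riemann's function, one would need this formula for most fractions with $q\le N^{1/2-\ep}$. That follows from the generalized Riemann hypothesis, but we know of no unconditional proof. We obtain the expected dimensions without~\eqref{eq:major}. We use only that the primes avoid one residue class modulo each small prime, and that they are as numerous as this permits. We therefore work with general sifted sets.

\medskip

Let $H\in\Z[X]$ be a primitive polynomial of degree $D\ge1$. For every prime $p$, let $\Omega_p$ be a proper subset of $\Z/p\Z$, possibly empty, consisting of roots of $H$. We set $\omega(p)=\#\Omega_p\le D$, and we assume that for some $\kappa>0$,
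\begin{equation}\label{eq:kappa}
\sum_{p\le y}\frac{\omega(p)\log p}{p}=\kappa\log y+\cO(1).
\end{equation}
We fix $\eta\in(0,\frac12]$ and define the sifted set
$$
\cS=\{n\ge1:\ n \bmod p\notin\Omega_p\ \mbox{ for every prime }p\le n^\eta\}.
$$
It has $\cO(N/(\log N)^\kappa)$ elements up to $N$. For $H=X$, $\Omega_p=\{0\}$ and $\eta=\frac12$, it consists of $1$ and the primes, and $\kappa=1$.

Throughout, $(a_n)$ is a complex sequence supported on $\cS$ with $|a_n|\le1$, and
$$
S_N(x)=\sum_{n\le N}a_ne(nx),\qquad F_s(x)=\sum_{n=1}^\infty\frac{a_ne(nx)}{n^s}.
$$
The convergence of the series at $x$ is measured by the abscissa
$$
\si(x)=\inf\{s>0: F_s(x)\mbox{ converges}\}=\inf\{s>0: S_N(x)=\cO(N^s)\}.
$$
A bounded function $\Phi$ belongs to $C^\gamma(x)$ if $\Phi(x+u)=P(u)+\cO(|u|^\gamma)$ for some polynomial $P$ of degree at most $\gamma$. Its H\"older exponent $h_\Phi(x)$ is the supremum of these $\gamma$. We write $\T=\R/\Z$, $|A|$ for the Lebesgue measure of a set $A$, $\dim A$ for its Hausdorff dimension, and $\cH^d$ for the $d$-dimensional Hausdorff measure. Intervals always have positive length.

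\subsection{Statement of our main results}

Our only hypothesis is that the trivial bound for $S_N$ is attained somewhere, up to a constant, for infinitely many $N$:
\begin{equation}\label{eq:hyp}
\limsup_{N\to\infty}\ \frac{(\log N)^\kappa}{N}\,\max_{x\in\T}|S_N(x)|>0.
\end{equation}

\begin{theo}\label{theo:conv}
Assume~\eqref{eq:hyp}.

$(i)$ For almost every $x$, we have $\si(x)=\frac12$.

$(ii)$ For every $t\in[\frac12,1]$ and every interval $I$, the set $\{x\in I:\si(x)=t\}$ is non-empty and has dimension $2(1-t)$. If $\frac12<t<1$, its $\cH^{2(1-t)}$-measure is infinite.

In particular, $F_s$ diverges almost everywhere if $s<\frac12$, and its set of divergence has dimension $2(1-s)$ if $\frac12\le s<1$.
\end{theo}

For $s>1$ the series converges absolutely, and we have the following counterpart of Jaffard's theorem.

\begin{theo}\label{theo:holder}
Assume~\eqref{eq:hyp}. Let $s>1$, and let $\Phi$ be $F_s$, its real part or its imaginary part.

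$(i)$ We have $h_\Phi(x)\ge s-1$ for every $x$, and $h_\Phi(x)=s-\frac12$ for almost every $x$.

$(ii)$ For every $h\in[s-1,s-\frac12]$ and every interval $I$, the set $\{x\in I:h_\Phi(x)=h\}$ is non-empty and has dimension $2(h-s+1)$.
\end{theo}

If $(a_n)$ is the indicator function of a set, the maximum in~\eqref{eq:hyp} is attained at $x=0$, and the hypothesis concerns only the number of elements of the set. By Chebyshev's estimate, Landau's theorem and Chen's theorem~\cite{Chen}, we obtain the following examples, where $\kappa$ is respectively $1$, $\frac12$ and $2$.

\begin{coro}\label{coro:ex}
Theorems~\ref{theo:conv} and~\ref{theo:holder} hold for the series $\sum_{n\in A}e(nx)/n^s$ when $A$ is any subset of positive upper relative density of one of the following sets:

$(i)$ the primes;

$(ii)$ the integers whose prime factors are all congruent to $1$ modulo $4$;

$(iii)$ the primes $p$ such that $p+2$ has at most two prime factors, each larger than $p^{1/10}$.
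\end{coro}

For example, the spectrum of singularities of $\sum_p\sin(2\pi px)/p^{3/2}$ is $2h-1$ on $[\frac12,1]$. The theorems also apply to the twin primes, provided that their number up to $N$ is not $o(N/\log^2N)$.

\subsection{More results around Theorem~\ref{theo:conv}}

Let $\tau(x)$ be the irrationality exponent of $x$. Formula~\eqref{eq:major} suggests that $\si(x)$ is usually equal to $1-1/\tau(x)$. By Jarn\'ik's theorem, the numbers with $\tau(x)=\tau$ form a set of dimension $2/\tau$. We prove that the prediction is correct on a subset of the same dimension.

\begin{theo}\label{theo:dio}
Assume~\eqref{eq:hyp}, and that $a_n\ge0$ for all $n$. Let $\tau\in(2,\infty)$ and $s>1$. The irrational numbers $x$ such that
$$
\tau(x)=\tau,\qquad\si(x)=1-\frac1\tau\qquad\mbox{and}\qquad h_{F_s}(x)=s-1+\frac1\tau
$$
form a set of dimension $2/\tau$.
\end{theo}

The three theorems are deduced from the next one, which replaces~\eqref{eq:major} in the whole range $q\le N^{1/2-\ep}$.

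\begin{theo}\label{theo:local}
Let $\delta>0$ and $0<\theta<\theta'<\frac12$. There is a constant $c>0$ such that, for every $\ell\in(0,\frac12)$, the following holds when $N$ is large enough in terms of $\cS,\delta,\theta,\theta',\ell$. Let
$$
f(x)=\sum_{\substack{\sqrt N<n\le N\\ n\in\cS}}b_ne(nx),\qquad|b_n|\le1,
$$
and suppose that $|f(\xi)|\ge\delta N/(\log N)^\kappa$ for some $\xi\in\T$. Let $E$ be the set of points $y=\xi+a/q$ such that $q\le N^{\theta'}$ and $|f(y)|\ge N^{1-\theta'}$. Then, for every interval $I$ of length~$\ell$,
$$
\big|\{x\in I:\ \textup{dist}(x,E)\le N^{-2\theta}\}\big|\ge c\,\ell.
$$
\end{theo}

\begin{Remark}
The applications depend on the fact that $c$ is independent of both $N$ and $\ell$. A loss of a power of $\log N$ would not be acceptable.
\end{Remark}

\subsection{Some further remarks}

The closest earlier result is due to Ramar\'e~\cite[Theorem~1.4]{Ram}. For a dense set of primes and $2\le Q\le\sqrt N$, he shows that $|S_N(a/q)|\ge S_N(0)/Q$ for $\gg Q^2/\log Q$ fractions with $q\le Q$. This does not locate the fractions, and their proportion may tend to $0$. Hence it does not produce points that are close to such fractions for infinitely many $N$.

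We also start from a first and a second moment over Farey fractions. The first moment identity is the one behind Montgomery's form of the large sieve~\cite{Mon1}, and Vaughan~\cite{Vau} used it to bound the $L^1$ norm of the sum over primes from below. The separate treatment of the small primes resembles the $W$-trick of Green~\cite{Gre}. Our contribution is to localize both moments to an arbitrary interval with no loss in the constants (Lemmas~\ref{lem:first} and~\ref{lem:second}).

Chen, Kerr, Maynard and Shparlinski~\cite{CKMS} proved almost everywhere lower bounds of size $\sqrt N$ for Weyl sums, and we pass from positive local density to full measure as they do. Their fourth moment argument does not apply here, because the fourth moment of $S_N$ is dominated by a few peaks. The upper bounds for the dimensions in Theorems~\ref{theo:conv} and~\ref{theo:holder} hold for all bounded coefficients. They go back to Salem and Zygmund~\cite{SZ} and to Jaffard~\cite{Jaf2}, and we include short proofs.

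For the set of all primes there has been much recent progress on pointwise estimates. Maynard, Pandey and Radziwi\l\l~\cite{MPR} lowered Vinogradov's exponent $4/5$ to $19/24$. The zero-free half-plane $\textup{Re}(s)>7/8$ of~\cite{OAI} gives~\eqref{eq:major} directly for $q\le N^{1/12-\ep}$, and theorems of Bombieri--Vinogradov type for exponential sums extend to $q\le N^{1/3-\ep}$ (see~\cite{Baz}). We use none of these results.

\medskip

The condition $\kappa>0$ is necessary: if $a_n=1$ for all $n$, then $\si(x)=0$ for $x\ne0$. Hypothesis~\eqref{eq:hyp} cannot be dropped either: with random signs on the primes, almost surely $\si(x)\le\frac12$ for all $x$.

Our description is metric, and we do not decide the convergence at a given point. In the generality of Corollary~\ref{coro:ex}, no criterion involving only the continued fraction of $x$ exists. Indeed, the primes with $\{p\sqrt2\}\le\frac12$ give $\si(\sqrt2)=1$ (see~\cite{Ram}), whereas the set of all primes gives $\si(\sqrt2)\le\frac45$ by Vinogradov's estimate. We also leave open the dimensions of the null sets where $\si(x)<\frac12$ or $h_\Phi(x)>s-\frac12$.

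\medskip

Section~\ref{sec:basic} contains the classical results that we quote and two elementary reductions. Theorem~\ref{theo:local} is proved in Section~\ref{sec:local}. Section~\ref{sec:upper} contains the upper bounds for the dimensions, and Section~\ref{sec:lower} completes the proofs of Theorems~\ref{theo:conv} and~\ref{theo:holder}. Theorem~\ref{theo:dio} is proved in Section~\ref{sec:dio}.

\section{Basic properties of sifted sets and of their exponential sums}\label{sec:basic}

From now on, constants may depend on the data defining $\cS$. Let $\cP$ be the set of primes with $\omega(p)>0$, and let $V(y)=\prod_{p\le y}(1-\omega(p)/p)$. Partial summation in~\eqref{eq:kappa} gives
\begin{equation}\label{eq:mertens}
\sum_{p\le y}\frac{\omega(p)}p=\kappa\log\log y+C+o(1),\qquad V(y)\asymp(\log y)^{-\kappa},\qquad\sum_{p\in\cP}\frac1p=\infty.
\end{equation}
If $p\in\cP$ and $p\nmid k$, the non-empty proper set $\Omega_p$ is not invariant under translation by $k$. Hence
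\begin{equation}\label{eq:shift}
1-\frac{\#(\Omega_p\cup(\Omega_p-k))}p\le1-\frac{\omega(p)+1}p\le\Big(1-\frac{\omega(p)}p\Big)\Big(1-\frac1p\Big).
\end{equation}

We quote three results: the large sieve inequality and its dual~\cite{Mon2}, the upper bound sieve~\cite[Theorem~2.2]{HR}, and the mass transference principle~\cite{BV}.

\begin{prop}\label{prop:tools}
$(i)$ Let $Y\subset\T$ be a finite $\rho$-separated set, and let $J$ be a set of $L$ consecutive integers. For all complex numbers $b_n$ and $c_y$,
$$
\sum_{y\in Y}\Big|\sum_{n\in J}b_ne(ny)\Big|^2\le(L+\rho^{-1})\sum_{n\in J}|b_n|^2,\qquad
\sum_{n\in J}\Big|\sum_{y\in Y}c_ye(ny)\Big|^2\le(L+\rho^{-1})\sum_{y\in Y}|c_y|^2.
$$

$(ii)$ Remove $\omega'(p)\le2D$ residue classes modulo each prime $p\le z$. The number of remaining integers in an interval of length $L\ge z$ is $\ll_D L\prod_{p\le z}(1-\omega'(p)/p)$.

$(iii)$ Let $0<d<1$, and let $B(y_j,r_j)$ be intervals of $\T$ with centers $y_j$ and radii $r_j\to0$. If $\limsup_jB(y_j,r_j^d)$ has full Lebesgue measure, then $\cH^d(I\cap\limsup_jB(y_j,r_j))=\infty$ for every interval $I$.
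\end{prop}

We first smooth the sums $S_N$. For $0<\lambda<\frac12$, let $w$ be a smooth function with compact support in $(0,1)$, such that $0\le w\le1$ and $w=1$ on $[\lambda,1-\lambda]$. Set
$$
f_N(x)=\sum_na_nw(n/N)e(nx).
$$
The elements of $\cS$ larger than $\sqrt N$ avoid $\Omega_p$ for all $p\le N^{\eta/2}$. By Proposition~\ref{prop:tools}$(ii)$, for large $N$ we thus have $|f_N-S_N|\le\sqrt N+C\lambda N/(\log N)^\kappa$, with $C$ independent of $\lambda$. Under~\eqref{eq:hyp} we can therefore fix $\lambda$, $w$, a number $\delta>0$, an infinite set $\cN$ of integers and points $\xi_N$ such that
\begin{equation}\label{eq:peak}
|f_N(\xi_N)|\ge\delta N/(\log N)^\kappa\qquad(N\in\cN).
\end{equation}
When all $a_n$ are non-negative, we take $\xi_N=0$.

The next proposition shows that a large value of $f_N$ affects all nearby points, including those at distance greater than $1/N$.

\begin{prop}\label{prop:window}
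Let $0<\rho\le1$, $\theta\ge0$ and $x\in\T$. Suppose that there are integers $N_j\to\infty$ and points $y_j$ such that
$$
|x-y_j|\le N_j^{-\rho}\qquad\mbox{and}\qquad|f_{N_j}(y_j)|\ge N_j^{1-\theta-o(1)}.
$$
Then $\si(x)\ge\rho-\theta$. For $s>1$ and $\Phi$ as in Theorem~\ref{theo:holder}, we have $h_\Phi(x)\le(s-1+\theta)/\rho$.
\end{prop}

\begin{proof}
We drop the index $j$. Suppose that $S_M(x)=\cO(M^t)$ with $t>0$. The function $u\mapsto w(u/N)e(u(y-x))$ has total variation $\cO(N^{1-\rho})$. Abel summation gives $f_N(y)\ll N^{t+1-\rho}$, so that $t\ge\rho-\theta$.

Let $\psi$ be the Schwartz function such that $\int\psi(v)e(-uv)\,\dd v$ equals $u^sw(u)$ for $u>0$ and vanishes for $u\le0$. All its moments vanish, and
$$
\int_\R\Phi(y-v/N)\psi(v)\,\dd v=c_\Phi N^{-s}f_N(y),\qquad c_\Phi\in\Big\{1,\frac12,\frac1{2i}\Big\}.
$$
Suppose that $\Phi\in C^\gamma(x)$. Since $\Phi$ is bounded, the estimate $\Phi(x+u)=P(u)+\cO(|u|^\gamma)$ holds for all real $u$. The polynomial contributes nothing to the integral, which is therefore
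$$
\ll\int_\R(N^{-\rho}+|v|/N)^\gamma|\psi(v)|\,\dd v\ll N^{-\rho\gamma}.
$$
Hence $1-\theta\le s-\rho\gamma$.
\end{proof}

\section{Proof of Theorem~\ref{theo:local}}\label{sec:local}

Replacing $b_n$ by $b_ne(n\xi)$ and translating $I$, we assume that $\xi=0$. We fix $\al$ and $\beta$ with $\theta<\al<\beta<\theta'$, and set
$$
z=N^{\eta/2},\qquad V=V(z).
$$
We put $b_n=0$ outside the range of summation of $f$. If $b_n\ne0$, then $n$ avoids $\Omega_p$ for all $p\le z$. By Proposition~\ref{prop:tools}$(ii)$ and~\eqref{eq:mertens},
\begin{equation}\label{eq:size}
\sum_n|b_n|^2\ll NV,\qquad|f(0)|\gg\delta NV.
\end{equation}

For a squarefree product $q$ of primes of $\cP$, we define
$$
u_q(n)=\prod_{p\mid q}\frac{\omega(p)-p\,\mathbf 1_{\Omega_p}(n)}{p-\omega(p)},\qquad m(q)=\prod_{p\mid q}\frac{\omega(p)}{p-\omega(p)}.
$$
For the primes, $u_q$ is $\mu(q)/\varphi(q)$ times the Ramanujan sum. In general $u_p$ has mean $0$ and mean square $m(p)$, and it equals $m(p)$ outside $\Omega_p$. By the Chinese remainder theorem, $u_q$ has mean square $m(q)$, and its Fourier expansion involves only the reduced fractions $a/q$.

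Let $z_0$ be a large number, to be chosen independently of $N$, and let $W$ be the product of the primes of $\cP$ up to $z_0$. Let $\cR$ be the set of squarefree integers $r\in(N^\al,N^\beta]$ whose prime factors all lie in $\cP\cap(z_0,z]$. Let $\cQ=\{dr:d\mid W,\ r\in\cR\}$, and let $\cF\subset\T$ be the set of reduced fractions with denominator in $\cQ$. Our test function is
$$
T(n)=\sum_{q\in\cQ}u_q(n)=\sum_{y\in\cF}\widehat T(y)e(ny),\qquad\mbox{and we set}\qquad G=\sum_{q\in\cQ}m(q)=\sum_{y\in\cF}|\widehat T(y)|^2.
$$
It satisfies
\begin{equation}\label{eq:TG}
T(n)=G\qquad\mbox{whenever }b_n\ne0.
\end{equation}
Let $\chi$ be the indicator function of the integers that avoid $\Omega_p$ for all $p\mid W$. Since $\sum_{d\mid W}u_d=\prod_{p\mid W}(1+u_p)=\chi/V(z_0)$, we also have
\begin{equation}\label{eq:factor}
T=\frac{\chi\,T_0}{V(z_0)},\quad\mbox{where }T_0=\sum_{r\in\cR}u_r,\qquad\mbox{and}\qquad\sum_{r\in\cR}m(r)=V(z_0)G.
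\end{equation}

\subsection{Structure of the proof}\label{ssec:structure}

We deduce the theorem from four lemmas, which are proved in Section~\ref{ssec:lemmas}. The constants $c_1,c_2,\dots$ and $C_1$ are positive, and do not depend on $\ell$, $z_0$, $N$ or $f$. The number $z_0$ is chosen after $\ell$, and $N$ is large in terms of both. We denote by $I'$ the interval of length $\ell/2$ with the same center as $I$.

The first lemma says that the moduli in $\cQ$ carry a fixed proportion of the total weight of the sieve.

\begin{lem}\label{lem:G}
For every $z_0$ and all large $N$, we have $VG\ge c_1$.
\end{lem}

By~\eqref{eq:TG}, we have $\sum_{y\in\cF}\widehat T(y)f(y)=Gf(0)$. The next lemma shows that every interval receives its share of this sum.

\begin{lem}\label{lem:first}
If $z_0$ is large enough in terms of $\ell$, then for all large $N$,
$$
\sum_{y\in\cF\cap I'}|\widehat T(y)f(y)|\ge c_2\,\ell NVG.
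$$
\end{lem}

\begin{lem}\label{lem:second}
For every $z_0$ and all large $N$,
$$
\sum_{y\in\cF\cap I'}|f(y)|^2\le C_1\,\ell N^2V.
$$
\end{lem}

The last lemma concerns the probability measure
$$
\nu=\frac1G\sum_{y\in\cF}|\widehat T(y)|^2\delta_y.
$$
Let $M=\lceil N^{2\theta}\rceil$, and let $K_M(x)=\sum_{|k|<M}(1-|k|/M)e(kx)$ be the Fej\'er kernel.

\begin{lem}\label{lem:nu}
Let $\ep>0$. If $z_0$ is large enough in terms of $\ep$, then $\|\nu*K_M-1\|_{L^2(\T)}\le\ep$ for all large $N$.
\end{lem}

The denominators in $\cF$ are at most $WN^\beta\le N^{\theta'}$, so that $\#\cF\le W^2N^{2\beta}$. By the Cauchy--Schwarz inequality, the points of $\cF\setminus E$ contribute at most
$$
N^{1-\theta'}\sum_{y\in\cF}|\widehat T(y)|\le WN^{1-\theta'+\beta}G^{1/2}=o(NVG)
$$
to the sum in Lemma~\ref{lem:first}. A second application of the Cauchy--Schwarz inequality, together with Lemma~\ref{lem:second}, gives
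$$
\Big(\frac{c_2}2\,\ell NVG\Big)^2\le\Big(\sum_{y\in\cF\cap E\cap I'}|\widehat T(y)f(y)|\Big)^2\le G\,\nu(E\cap I')\cdot C_1\ell N^2V.
$$
By Lemma~\ref{lem:G}, we obtain
\begin{equation}\label{eq:nuE}
\nu(E\cap I')\ge\frac{c_2^2}{4C_1}\,\ell VG\ge c_3\,\ell.
\end{equation}

Let $U$ be the set of points at distance at most $1/M$ from $E\cap I'$. For large $N$ it is contained in $I$. Since $0\le K_M(x)\le1/(4Mx^2)$ for $|x|\le\frac12$, at least half of the mass of $K_M$ lies in $[-1/M,1/M]$. Therefore
$$
\frac12\,\nu(E\cap I')\le\int_U\nu*K_M(x)\,\dd x\le|U|+\|\nu*K_M-1\|_{L^2(\T)}.
$$
We choose $z_0$ so that Lemma~\ref{lem:first} holds and Lemma~\ref{lem:nu} holds with $\ep=c_3\ell/4$. Then~\eqref{eq:nuE} gives $|U|\ge c_3\ell/4$. As $1/M\le N^{-2\theta}$, the theorem follows with $c=c_3/4$.

\subsection{Proofs of the lemmas}\label{ssec:lemmas}

For $k\ne0$ we set
$$
\ep_k=\prod_{p\mid W,\ p\nmid k}\Big(1-\frac1p\Big)\le1.
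$$
By~\eqref{eq:mertens}, for each fixed $k$ we have $\ep_k\to0$ as $z_0\to\infty$. By~\eqref{eq:shift},
\begin{equation}\label{eq:classes}
\#\{n\bmod W:\ \chi(n)=\chi(n+k)=1\}\le\ep_kV(z_0)W.
\end{equation}

\subsubsection{Proof of Lemma~\ref{lem:G}}

Let $\gamma=(\al+\beta)/2$. Fix an integer $j$ with $\beta/j\le\eta/2$, and a number $\lambda\in(0,\al/j)$ with $2\kappa\lambda<\beta-\gamma$. For large $N$, the set $\cR$ contains every product $r_1r_2$ in which
\begin{itemize}
\item $r_1$ is a product of $j$ distinct primes of $\cP\cap(N^{\al/j},N^{\gamma/j}]$;
\item $r_2\le N^{\beta-\gamma}$ divides the product $\Pi$ of the primes of $\cP\cap(z_0,N^\lambda]$.
\end{itemize}
These products are distinct. By~\eqref{eq:mertens}, the sum of $m(r_1)$ tends to $(\kappa\log(\gamma/\al))^j/j!>0$. Moreover,
$$
\sum_{r\mid\Pi}m(r)=\frac{V(z_0)}{V(N^\lambda)},\qquad
\sum_{r\mid\Pi}m(r)\log r=\frac{V(z_0)}{V(N^\lambda)}\sum_{p\mid\Pi}\frac{\omega(p)\log p}p.
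$$
The last sum over $p$ is at most $\kappa\lambda\log N+\cO(1)\le\frac12(\beta-\gamma)\log N$. By Markov's inequality, the divisors $r_2\le N^{\beta-\gamma}$ carry at least half of $\sum_{r\mid\Pi}m(r)$. Now~\eqref{eq:factor} gives $G\gg1/V(N^\lambda)\gg1/V$, with constants independent of $z_0$.

\subsubsection{Proof of Lemma~\ref{lem:first}}

Let $\phi$ be a smooth function on $\T$ supported in $I'$, with $0\le\phi\le1$ and $\int\phi\ge\ell/4$. We take it to be a translate of a function depending only on $\ell$. Writing $\phi(x)=\sum_k\widehat\phi(k)e(kx)$ and using~\eqref{eq:TG}, we get
\begin{equation}\label{eq:first}
\sum_{y\in\cF}\widehat T(y)\phi(y)f(y)=\widehat\phi(0)\,Gf(0)+\sum_{k\ne0}\widehat\phi(k)\sum_nb_nT(n+k).
\end{equation}

Let $k\ne0$. On a progression $n=n_0+Wj$, the function $T_0(n+k)$ is a trigonometric polynomial in $j$ with frequencies $Wa/r$, where $r\in\cR$ and $(a,r)=1$. Since $(W,r)=1$, these frequencies are distinct modulo $1$, and they are $N^{-2\beta}$-separated. As $2\beta<1$, Proposition~\ref{prop:tools}$(i)$ and~\eqref{eq:factor} give, for large $N$ and uniformly in $k$ and $n_0$,
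$$
\sum_{\substack{1\le n\le N\\ n\equiv n_0\bmod W}}|T_0(n+k)|^2\le\Big(\frac NW+1+N^{2\beta}\Big)\sum_{r\in\cR}m(r)\le\frac{2N}W\,V(z_0)G.
$$
We sum this over the classes counted in~\eqref{eq:classes}. Using~\eqref{eq:factor} again, we find
$$
\sum_{1\le n\le N}\chi(n)|T(n+k)|^2\le\frac{\ep_kV(z_0)W}{V(z_0)^2}\cdot\frac{2N}W\,V(z_0)G=2\ep_kNG.
$$
Now $\chi(n)=1$ whenever $b_n\ne0$. By the Cauchy--Schwarz inequality,~\eqref{eq:size} and Lemma~\ref{lem:G},
$$
\Big|\sum_nb_nT(n+k)\Big|\ll(NV)^{1/2}(\ep_kNG)^{1/2}\ll\ep_k^{1/2}NVG,
$$
where the constants do not depend on $k$ or $z_0$.

By dominated convergence, $\sum_{k\ne0}|\widehat\phi(k)|\,\ep_k^{1/2}$ tends to $0$ as $z_0\to\infty$, and this sum does not depend on the position of $I$. By~\eqref{eq:size}, the first term on the right of~\eqref{eq:first} has modulus $\gg\delta\ell NVG$. For large $z_0$ the other terms contribute at most half as much, which proves the lemma.

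\subsubsection{Proof of Lemma~\ref{lem:second}}

Let $P$ be a trigonometric polynomial with $|P|\ge1$ on $I'$ and $\int|P|^2\le\ell$. We again take a translate of a polynomial depending only on $\ell$, and denote its degree by $L$. The set $\cF$ is $(WN^\beta)^{-2}$-separated. Proposition~\ref{prop:tools}$(i)$, applied to $Pf$, gives for large $N$
$$
\sum_{y\in\cF\cap I'}|f(y)|^2\le2N\int_\T|Pf|^2\le2N\ell\Big(\sum_n|b_n|^2+\sum_{0<|k|\le2L}\ \sum_n|b_nb_{n+k}|\Big).
$$
Here we used that the Fourier coefficients of $|P|^2$ are bounded by $\ell$. For fixed $k\ne0$, Proposition~\ref{prop:tools}$(ii)$ and~\eqref{eq:shift} give
$$
\sum_n|b_nb_{n+k}|\ll NV\prod_{\substack{p\in\cP,\ p\le z\\ p\nmid k}}\Big(1-\frac1p\Big)=o(NV).
$$
The lemma now follows from~\eqref{eq:size}.

\subsubsection{Proof of Lemma~\ref{lem:nu}}

Write $\widehat\nu(k)=\int e(ky)\,\dd\nu(y)$. By Parseval's identity, it is enough to show that $\sum_{0<|k|<M}|\widehat\nu(k)|^2\le\ep^2$. The number $G\widehat\nu(k)$ is the mean value of the periodic function $T(n)T(n+k)$, and we bound it in two ways.

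The periods of $\chi$ and $T_0$ are coprime. Hence~\eqref{eq:factor},~\eqref{eq:classes} and the Cauchy--Schwarz inequality for $T_0$ give
\begin{equation}\label{eq:nu1}
|\widehat\nu(k)|\le\frac1G\cdot\frac{\ep_kV(z_0)}{V(z_0)^2}\cdot V(z_0)G=\ep_k\qquad(k\ne0).
\end{equation}

On the other hand, the functions $u_q$ have disjoint spectra, so that
$$
G\,\widehat\nu(k)=\sum_{q\in\cQ}\prod_{p\mid q}\frac{p\,\#(\Omega_p\cap(\Omega_p-k))-\omega(p)^2}{(p-\omega(p))^2}.
$$
Let $R(k)$ be the resultant of $H(X)$ and $H(X+k)$. It is a non-zero polynomial in $k$ with integer coefficients, and $\Omega_p\cap(\Omega_p-k)$ is empty unless $p\mid R(k)$. Since $p-\omega(p)\ge p/(D+1)$, the factor at $p$ is $\cO(\gcd(p,R(k))/p^2)$. Suppose that $R(k)\ne0$ and $|k|<M$. Every $q\in\cQ$ lies in $(N^\al,N]$, so the divisor bound gives
$$
G\,|\widehat\nu(k)|\le N^{o(1)}\sum_{d\mid R(k)}d\sum_{\substack{q>N^\al\\ d\mid q}}\frac1{q^2}\le N^{o(1)}\sum_{d\mid R(k)}\frac2{N^\al}\le N^{-\al+o(1)}.
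$$
We use~\eqref{eq:nu1} for the finitely many zeros of $R$. As $G\ge c_1$, we obtain
$$
\sum_{0<|k|<M}|\widehat\nu(k)|^2\le\sum_{k\ne0,\ R(k)=0}\ep_k^2+N^{2\theta-2\al+o(1)}.
$$
The first term tends to $0$ as $z_0\to\infty$. The second tends to $0$ as $N\to\infty$, because $\theta<\al$. This proves the lemma, and with it Theorem~\ref{theo:local}.

\section{Proof of Theorems~\ref{theo:conv} and~\ref{theo:holder}, upper bounds}\label{sec:upper}

This section uses only that $|a_n|\le1$. The letters $N$ and $L$ denote powers of $2$.

\begin{prop}\label{prop:upper}
Let $s>1$ and let $\Phi$ be as in Theorem~\ref{theo:holder}. Then $h_\Phi\ge s-1$ everywhere. For $t\in[\frac12,1)$, the sets $\{\si>t\}$ and $\{h_\Phi<s-t\}$ have zero $\cH^{2(1-t)}$-measure.
\end{prop}

\begin{proof}
Each of the two sets is a countable union of the corresponding sets with $t$ replaced by some $t'\in(t,1)$. It is thus enough to bound their dimensions by $2(1-t)$ for $t\in(\frac12,1)$.

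Let $S_N^*=\max_{M\le N}|S_M|$. We have $S_M(x)=\int_\T S_N(x-y)\sum_{n\le M}e(ny)\,\dd y$, and the kernel is at most $\min(N,1/|y|)$ for $|y|\le\frac12$. Hence $\|S_N^*\|_2\ll\sqrt N\log N$. By Abel summation, $S_N^*(x)\le8S_N^*(x')$ if $|x-x'|\le1/N$. It follows that the set $\{S_N^*\ge N^t\}$ is covered by $\cO(N^{2-2t}\log^2N)$ intervals of length $1/N$. A point with $\si(x)>t$ belongs to this set for infinitely many $N$. Therefore $\dim\{\si>t\}\le2(1-t)$.

Since $h_\Phi\ge h_{F_s}$, we may now take $\Phi=F_s$. Write $F_s=\sum_N\Delta_N$, where $\Delta_N$ contains the terms with $N\le n<2N$, so that $\|\Delta_N\|_\infty\le N^{1-s}$. We use the following standard criterion: if $\gamma>0$ is not an integer and
\begin{equation}\label{eq:crit}
|\Delta_N(y)|\ll(N^{-1}+|y-x|)^\gamma\qquad\mbox{for all $N$ and all $y\in\R$,}
\end{equation}
then $h_{F_s}(x)\ge\gamma$.

To see this, note that $\Delta_N$ is reproduced by convolution with a Schwartz kernel at scale $1/N$. Hence~\eqref{eq:crit} gives $\Delta_N^{(j)}(y)\ll_jN^{j-\gamma}$ for $|y-x|\le1/N$. The Taylor polynomials $P_N$ of degree $\lfloor\gamma\rfloor$ of the $\Delta_N$ at $x$ thus have a convergent sum. For small $u$, both
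$$
\sum_{N\le1/|u|}|\Delta_N(x+u)-P_N(u)|\qquad\mbox{and}\qquad\sum_{N>1/|u|}|P_N(u)|
$$
are $\cO(|u|^\gamma)$, while
$$
\sum_{N>1/|u|}|\Delta_N(x+u)|\ll\sum_{N>1/|u|}\min(|u|^\gamma,N^{1-s})\ll|u|^\gamma\log(1/|u|).
$$
This proves the criterion. Taking $\gamma<s-1$, we get $h_{F_s}\ge s-1$ everywhere.

Now let $\gamma>s-t$ be a non-integer. By Proposition~\ref{prop:tools}$(i)$, the set $\{|\Delta_N|\ge L^{-\gamma}\}$ is covered by $\cO(N^{2-2s}L^{2\gamma})$ intervals of length $1/N$. Let $B_L$ be the $1/L$-neighborhood of the union of these sets over $N\ge L$. Since $s>1$, the set $B_L$ is covered by $\cO(L^{2(\gamma-s+1)})$ intervals of length $3/L$. Hence $\dim\limsup_LB_L\le2(\gamma-s+1)$.

Suppose that $x\notin B_L$ for all $L\ge L_0$. If $\min(N,1/|y-x|)\ge L_0$, let $L$ be the largest power of $2$ not exceeding this minimum. Then $|\Delta_N(y)|<L^{-\gamma}$. In the remaining case we use $|\Delta_N|\le1$. Thus~\eqref{eq:crit} holds, and $h_{F_s}(x)\ge\gamma$. Letting $\gamma$ decrease to $s-t$ gives $\dim\{h_{F_s}<s-t\}\le2(1-t)$.
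\end{proof}

Applying the proposition with values slightly smaller than $t$, we also obtain
\begin{equation}\label{eq:dimupper}
\dim\{\si\ge t\}\le2(1-t),\qquad\dim\{h_\Phi\le s-t\}\le2(1-t)\qquad(\tfrac12<t\le1).
\end{equation}

\section{Proof of Theorems~\ref{theo:conv} and~\ref{theo:holder}, lower bounds}\label{sec:lower}

For $N\in\cN$ and $0<\theta'<\frac12$, let $E_N(\theta')$ be the finite set of points $y=\xi_N+a/q$ such that $q\le N^{\theta'}$ and $|f_N(y)|\ge N^{1-\theta'}$. For $0<\theta<\theta'$, let $U_N(\theta,\theta')$ be the set of points at distance at most $N^{-2\theta}$ from $E_N(\theta')$. By~\eqref{eq:peak}, Theorem~\ref{theo:local} applies to $f_N$ for large $N\in\cN$. Hence, for every interval $I$ of length less than $\frac12$,
$$
\Big|I\cap\limsup_{N\in\cN}U_N(\theta,\theta')\Big|\ge\limsup_{N\in\cN}|I\cap U_N(\theta,\theta')|\ge c\,|I|.
$$
As $c$ does not depend on $I$, Lebesgue's density theorem gives
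\begin{equation}\label{eq:full}
\Big|\limsup_{N\in\cN}U_N(\theta,\theta')\Big|=1\qquad(0<\theta<\theta'<\tfrac12).
\end{equation}

\subsection{Proof of Theorems~\ref{theo:conv} and~\ref{theo:holder}, part $(i)$}

By~\eqref{eq:full} and Proposition~\ref{prop:window} with $\rho=2\theta$, almost every $x$ satisfies
$$
\si(x)\ge2\theta-\theta'\qquad\mbox{and}\qquad h_\Phi(x)\le\frac{s-1+\theta'}{2\theta}.
$$
We let $\theta$ and $\theta'$ tend to $\frac12$ along a sequence. This gives $\si\ge\frac12$ and $h_\Phi\le s-\frac12$ almost everywhere. The remaining inequalities are contained in Proposition~\ref{prop:upper}, with $t=\frac12$.

\subsection{Proof of Theorems~\ref{theo:conv} and~\ref{theo:holder}, part $(ii)$}\label{ssec:dim}

We write $h=s-t$. The case $t=\frac12$ follows from part $(i)$. In the other cases the upper bounds are given by~\eqref{eq:dimupper}.

\medskip

\noindent{\bf Case $\frac12<t<1$.} Let $\theta=1-t$, and let $\theta_j\in(\theta,\frac12)$ decrease to $\theta$. By~\eqref{eq:full}, for every $j$ there is a finite set $\cN_j\subset\cN\cap[j,\infty)$ such that
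$$
\Big|\bigcup_{N\in\cN_j}U_N(\theta,\theta_j)\Big|\ge1-2^{-j}.
$$
Consider the triples $(j,N,y)$ with $N\in\cN_j$ and $y\in E_N(\theta_j)$. There are finitely many of them for each $j$. Almost every $x$ lies in $B(y,N^{-2\theta})$ for infinitely many triples. Let $X_\theta$ be the set of points that lie in $B(y,1/N)$ for infinitely many triples. Proposition~\ref{prop:tools}$(iii)$ gives
\begin{equation}\label{eq:X}
\cH^{2\theta}(X_\theta\cap I)=\infty\qquad\mbox{for every interval }I.
\end{equation}
By Proposition~\ref{prop:window} with $\rho=1$, every $x\in X_\theta$ satisfies $\si(x)\ge t$ and $h_\Phi(x)\le s-t$. By Proposition~\ref{prop:upper}, both inequalities are equalities outside a set of zero $\cH^{2\theta}$-measure. Together with~\eqref{eq:X}, this settles the case.

\medskip

\noindent{\bf Case $t=1$.} For $j\ge3$, let $O_j$ be the union of the open intervals $B(y,1/N)$ with $N\in\cN$, $N\ge j$ and $y\in E_N(1/j)$. By Theorem~\ref{theo:local}, each $O_j$ is dense. By Baire's theorem, $\bigcap_jO_j$ meets every interval. Proposition~\ref{prop:window} with $\rho=1$ and $\theta=0$ shows that $\si\ge1$ and $h_\Phi\le s-1$ on this set. The opposite inequalities hold everywhere.

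\medskip

Finally, for $s>0$ the set of divergence of $F_s$ contains $\{\si>s\}$ and is contained in $\{\si\ge s\}$, and it grows as $s$ decreases. This gives the last assertion of Theorem~\ref{theo:conv}.

\section{Proof of Theorem~\ref{theo:dio}}\label{sec:dio}

We take $\theta=1/\tau$ and use the set $X_\theta$ of Section~\ref{ssec:dim}. Here $\xi_N=0$, so the centers of the intervals are rational. If $x\in X_\theta$ is irrational, then for infinitely many $j$ there are $N\ge j$ and $a/q$ such that
$$
\Big|x-\frac aq\Big|\le\frac1N\le q^{-1/\theta_j}.
$$
These fractions tend to $x$, so their denominators tend to infinity. Since $\theta_j\to1/\tau$, we get $\tau(x)\ge\tau$.

The set $\{x:\tau(x)\ge\tau'\}$ has dimension at most $2/\tau'$, by the usual covering with intervals around the fractions. Hence $\{x:\tau(x)>\tau\}$ has zero $\cH^{2/\tau}$-measure. With the results of Section~\ref{ssec:dim}, this shows that $\cH^{2/\tau}$-almost every $x\in X_\theta$ satisfies the three equalities of the theorem. The lower bound for the dimension follows from~\eqref{eq:X}, and the upper bound from~\eqref{eq:dimupper}.

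\def\refname{Bibliography}
\begin{thebibliography}{99}

\bibitem{Baz} P. Bazin, {\em A Bombieri--Vinogradov theorem for exponential sums over products of $k$ primes}, preprint (2026), arXiv:2607.15137.

\bibitem{BV} V. Beresnevich and S. Velani, {\em A mass transference principle and the Duffin--Schaeffer conjecture for Hausdorff measures}, Ann. of Math. {\bf 164} (2006), 971--992.

\bibitem{CU} F. Chamizo and A. Ubis, {\em Multifractal behavior of polynomial Fourier series}, Adv. Math. {\bf 250} (2014), 1--34.

\bibitem{CKMS} C. Chen, B. Kerr, J. Maynard and I. E. Shparlinski, {\em Metric theory of Weyl sums}, Math. Ann. {\bf 385} (2023), 309--355.

\bibitem{Chen} J. R. Chen, {\em On the representation of a larger even integer as the sum of a prime and the product of at most two primes}, Sci. Sinica {\bf 16} (1973), 157--176.

\bibitem{Gre} B. Green, {\em Roth's theorem in the primes}, Ann. of Math. {\bf 161} (2005), 1609--1636.

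\bibitem{HR} H. Halberstam and H.-E. Richert, {\em Sieve methods}, Academic Press, London, 1974.

\bibitem{HL} G. H. Hardy and J. E. Littlewood, {\em Some problems of `Partitio numerorum'; III: On the expression of a number as a sum of primes}, Acta Math. {\bf 44} (1923), 1--70.

\bibitem{Jaf1} S. Jaffard, {\em The spectrum of singularities of Riemann's function}, Rev. Mat. Iberoamericana {\bf 12} (1996), 441--460.

\bibitem{Jaf2} S. Jaffard, {\em Multifractal formalism for functions. Part I: Results valid for all functions}, SIAM J. Math. Anal. {\bf 28} (1997), 944--970.

\bibitem{MPR} J. Maynard, M. Pandey and M. Radziwi\l\l, {\em Exponential sums over primes}, preprint (2026), arXiv:2608.14777.

\bibitem{Mon1} H. L. Montgomery, {\em A note on the large sieve}, J. London Math. Soc. {\bf 43} (1968), 93--98.

\bibitem{Mon2} H. L. Montgomery, {\em The analytic principle of the large sieve}, Bull. Amer. Math. Soc. {\bf 84} (1978), 547--567.

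\bibitem{OAI} OpenAI, {\em The quasi-Riemann hypothesis: a zero-free half-plane $\Re s>7/8$}, preprint (2026), github.com/openai/math.

\bibitem{Ram} O. Ramar\'e, {\em Cusps of primes in dense subsequences -- Bypassing the $W$-trick}, preprint (2024), arXiv:2412.11527.

\bibitem{RS} T. Rivoal and S. Seuret, {\em Hardy--Littlewood series and even continued fractions}, J. Anal. Math. {\bf 125} (2015), 175--225.

\bibitem{SZ} R. Salem and A. Zygmund, {\em Capacity of sets and Fourier series}, Trans. Amer. Math. Soc. {\bf 59} (1946), 23--41.

\bibitem{SU} S. Seuret and A. Ubis, {\em Local $L^2$-regularity of Riemann's Fourier series}, Ann. Inst. Fourier {\bf 67} (2017), 2237--2264.

\bibitem{Vau} R. C. Vaughan, {\em The $L^1$ mean of exponential sums over primes}, Bull. London Math. Soc. {\bf 20} (1988), 121--123.

\end{thebibliography}

\end{document}
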